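\documentclass[oneside,reqno]{amsart}
\usepackage{amssymb,amsmath,mathtools,enumitem,a4wide}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\T}{\mathbb{T}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\begin{document}

\title[Pathwise uniqueness below the Yamada--Watanabe exponent]{Pathwise uniqueness below the Yamada--Watanabe exponent\\ for SPDEs with function-valued noise}
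\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Pathwise uniqueness, Yamada--Watanabe theorem, stochastic heat equation, H\"older coefficients, regularization by noise}
\subjclass[2020]{Primary: 60H15, Secondary: 60H50}

\begin{abstract}
We prove pathwise uniqueness, strong existence and a comparison principle for stochastic heat equations whose diffusion coefficient is H\"older continuous of order less than $\frac12$. The results hold in every space dimension. The noise is function-valued and may consist of a single Brownian motion. If its spatial regularity is exactly $\kappa\in(0,1)$ and the coefficient is nondegenerate, then every order above $\max\{\frac{\kappa}{1+\kappa},\frac{1-\kappa}{2-\kappa}\}$ is allowed. For $\kappa=\frac12$ this bound equals $\frac13$. For spatially constant noise, Barlow's counterexample rules out every order below $\frac12$.

The main tool is a non-flatness estimate: the modulus of the gradient of any solution has finite negative moments of every order less than one.
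\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

The paper \cite{YW} of Yamada and Watanabe contains two celebrated results. The first turns weak existence and pathwise uniqueness into strong existence. The second supplies the uniqueness for the scalar equation $\dd X=\sigma(X)\dd B$:
\begin{equation}\label{eq:YW}
\sigma\text{ is H\"older continuous of order }\tfrac12\implies\text{pathwise uniqueness}.
\end{equation}
The first result is now available for SPDEs in great generality, through work of Ondrej\'at \cite{Ond}, Kurtz \cite{Kurtz} and Theewis \cite{Theewis}, among others. What limits its use is the hypothesis of pathwise uniqueness. The present paper concerns that hypothesis.

For SDEs, the exponent in \eqref{eq:YW} cannot be lowered, even under uniform ellipticity. For every $\alpha<\frac12$, Barlow \cite{Barlow} constructed an $\alpha$-H\"older $\sigma$, bounded between two positive constants, for which there is no strong solution. The criteria of Nakao \cite{Nakao} and Le Gall \cite{LeGall} allow jumps of $\sigma$, but require finite variation or finite quadratic variation.

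Now consider the stochastic heat equation
\begin{equation}\label{eq:intro}
\dd u=\big(\Delta u+f(u)\big)\dd t+\sigma(u)\sum_k e_k(x)\dd B_k,\qquad x\in\R^d,
\end{equation}
with independent Brownian motions $B_k$ and $\sup_x\sum_ke_k(x)^2<\infty$. Viot \cite{Viot} first adapted the argument behind \eqref{eq:YW} to such equations. Mytnik, Perkins and Sturm \cite[Th.\ 1.6]{MPS} proved pathwise uniqueness for \eqref{eq:intro} under the Yamada--Watanabe condition, and the exponent $\frac12$ also appears in results for nonlinear operators \cite{DGG,SZ}. For distribution-valued noise, the pathwise uniqueness theorems in \cite{MPS,MP,RS,LXY} require larger exponents, up to $\frac34$ for space-time white noise. For white noise and nondegenerate $\sigma$, Han \cite{Han} recently reached all positive H\"older orders, but for uniqueness in law.

Since \eqref{eq:intro} resembles a continuum of scalar SDEs, Barlow's example suggests that $\frac12$ is a barrier for it as well. We show that the barrier disappears when the noise is rough in space. Suppose that $e=(e_k)$ has regularity exactly $\kappa\in(0,1)$ at all points and all small scales (Definition \ref{def:rough}). Let $f$ be bounded and Lipschitz, and let $\sigma$ be bounded and bounded away from zero. Our main result, Theorem \ref{th:main}, gives pathwise uniqueness and strong existence whenever $\sigma$ is $\alpha$-H\"older with
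\begin{equation}\label{eq:threshold}
\alpha>\alpha_*(\kappa)\coloneqq\max\Big\{\frac{\kappa}{1+\kappa},\,\frac{1-\kappa}{2-\kappa}\Big\}.
\end{equation}
Note that $\alpha_*(\kappa)<\frac12$ for every $\kappa\in(0,1)$ and that $\alpha_*(\frac12)=\frac13$. In particular, the following equations are strongly well-posed for all $\alpha>\frac13$ and all $d\geq1$.
\begin{enumerate}[label=\alph*)]
\item Equation \eqref{eq:intro} driven by noise with spatial covariance $\exp(-|x-y|)$.
\item The equation with a \emph{single} Brownian motion
\[
\dd u=\Delta u\dd t+\sigma(u)\Big(1+\epsilon\sum_{n\geq0}2^{-n/2}\sin(2^nx_1)\Big)\dd B,\qquad \epsilon\neq0.
\]
For $\epsilon=0$ and Barlow's $\sigma$, pathwise uniqueness fails.
\item The equation $\dd u=\Delta u\dd t+\sigma(u)\dd B$, perturbed by an arbitrarily small nonzero multiple of an independent additive noise as in a). Here $\sigma$ may vanish.
\end{enumerate}
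As b) shows, the noise need not be nondegenerate on any function space.

Let us explain the mechanism for $\kappa>\frac12$. For two solutions $u,v$, the Yamada--Watanabe argument produces the error $\eps^{2\alpha-1}\P(|u-v|\leq\eps)$. This is useless for $\alpha<\frac12$, since we expect $u=v$. Instead, we compare $v(x)$ with $u(x+h)$ and average over $h\in[0,\delta]^d$. The error becomes
\[
\eps^{-1}\big(\eps^{2\alpha}+\delta^{2\kappa}\big)\,\delta^{-d}\int_{[0,\delta]^d}\P\big(|u(x+h)-v(x)|\leq\eps\big)\dd h.
\]
If $u$ has no flat pieces, then $u(x+h)$ sweeps an interval of length about $\delta$. The average is then about $\eps/\delta$, \emph{whatever the value of $v(x)$}. Taking $\eps\approx\delta^{1+\kappa}$, the error tends to zero.

The main work is to exclude flat pieces. At scale $r$, the spatial variation of the noise creates oscillations of size $r^{1+\kappa}$, while the irregularity of $\sigma$ can sustain oscillations of size $r^{1/(1-\alpha)}$. For $\alpha>\frac{\kappa}{1+\kappa}$ the former dominate near critical points of $u$, and this yields a small ball estimate for $\nabla u$ (Theorem \ref{th:smallball}). For $\kappa\leq\frac12$ we also need a corrector for the high frequencies of the noise, which accounts for the second term in \eqref{eq:threshold}.

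Several ingredients come from earlier work. Comparing solutions at different points is Kru\v{z}kov's doubling of variables \cite{Kruzkov}, used for SPDEs in e.g.\ \cite{DV,DGG}. There it serves to handle the differential operator, and the error from the noise is controlled by taking $\delta$ small in terms of $\eps$. We use the opposite regime $\eps\ll\delta$. The bootstrap in Lemma \ref{lem:gradient} is modelled on the improved regularity near zeros in \cite{MPS,MP}. Freezing the coefficient on a short final time interval is an idea of Fournier and Printems \cite{FP}, applied to SPDEs in \cite{DR}. The telescoping sum in Lemma \ref{lem:corrector} is the semigroup form of Young's product estimate, see \cite{OW}.

We do not prove that \eqref{eq:threshold} is optimal. Its first term comes from the scaling just described, but the second may well be an artefact of the corrector.

\subsection*{Overview of the paper}
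Section \ref{sec:prelim} introduces a convenient form of moment bounds and records an It\^o inequality. Section \ref{sec:setting} gives the assumptions, the notion of solution and examples. In Section \ref{sec:main} we state the main theorem, establish the non-flatness estimates, construct the corrector and complete the proof. The examples are verified in Appendix \ref{app}.

\subsection*{Notation}
We fix $d\geq1$ and $T\in(0,\infty)$, and write
\begin{itemize}
\item $U$: a real separable Hilbert space, with inner product $\la\cdot,\cdot\ra$ and norm $\|\cdot\|$,
\item $W$: a $U$-cylindrical Brownian motion on $(\Omega,\F,\P,(\F_t))$, with complete filtration,
\item $P_\tau=\exp(\tau\Delta)$: the heat semigroup on $\R^d$, with kernel $p_\tau$,
\item $S_{t_0}\coloneqq[t_0,T]\times\R^d$, and $\varrho(z,z')\coloneqq|t-t'|^{1/2}+|x-x'|$ for $z=(t,x)$, $z'=(t',x')$,
\item $a\lesssim b$: $a\leq Cb$, with $C$ independent of the running times, points and scales,
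\item $O(r^\infty)$: a quantity that is $\lesssim r^n$ for every fixed $n$, as $r\downarrow0$.
\end{itemize}
We also use $\|\cdot\|$ for the operator norm on $U$ and for the Euclidean norm of finite arrays of elements of $U$.

\section{Preliminaries}\label{sec:prelim}

\subsection{Domination up to random constants}

For two families of nonnegative random variables, we write $X\preceq Y$ if $X\leq\xi Y$ a.s., where for every $p<\infty$ the norms $\|\xi\|_{L^p(\Omega)}$ are bounded uniformly over the family. For deterministic $Y$, this means that $\|X\|_{L^p(\Omega)}\lesssim Y$ for all $p<\infty$. The following rules will be used without further mention.
\begin{itemize}
\item By H\"older's inequality, $\preceq$ is transitive and respects sums, products and positive powers.
\item By Markov's inequality, $X\preceq r^\gamma$ implies $\P(X>r^{\gamma'})=O(r^\infty)$ for $\gamma'<\gamma$.
\item Let $X_y$ be jointly measurable and $X_y\preceq\sum_{k=1}^nb_k(y)Z_k$, where the $b_k\geq0$ are deterministic and the $Z_k\geq 0$ do not depend on $y$. Then $\int X_y\dd y\preceq\sum_kZ_k\int b_k(y)\dd y$. This follows by applying Minkowski's inequality to $\int\xi_yb_k(y)\dd y$.
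\end{itemize}

We will bound quadratic variations by quantities that are not adapted. The next lemma transfers such bounds to the martingale.

\begin{lemma}\label{lem:mart}
Let $M$ range over a family of terminal values of continuous $\R^d$-valued martingales starting at $0$. Let $V^2$ be the trace of the terminal quadratic variation, and suppose that $V\preceq1$. Then for every $\eta\in(0,1)$,
\[
|M|\preceq r^{-\eta}(V+r),\qquad r\in(0,1].
\]
\end{lemma}
\begin{proof}
For a Brownian motion $B$, the variable $\sup_{s>0}|B_s|/(s^{(1-\eta)/2}+s^{(1+\eta)/2})$ has all moments, by scaling and summation over dyadic intervals. The Dambis--Dubins--Schwarz theorem, applied to each coordinate, therefore gives $|M|\preceq V^{1-\eta}+V^{1+\eta}$. Finally, $V^{1-\eta}\leq r^{-\eta}(V+r)$ and $V^{1+\eta}\preceq V$.
\end{proof}

\subsection{Stochastic convolutions}

For $j\geq1$ and $\gamma\geq0$ we have
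\begin{equation}\label{eq:kernel}
\int\nabla^jp_\tau(y)\dd y=0,\qquad\int|\nabla^jp_\tau(y)|\,|y|^\gamma\dd y\lesssim\tau^{(\gamma-j)/2}.
\end{equation}
Thus $\nabla^jP_\tau g$ has size $\tau^{(\gamma-j)/2}$ if $g$ is $\gamma$-H\"older with values in a Banach space.

Let $F$ and $G$ be bounded, progressively measurable random fields with values in $\R$ and $U$, respectively. Put
\[
I_{t_0}[F,G](t,x)\coloneqq\int_{t_0}^tP_{t-s}F(s)(x)\dd s+\int_{t_0}^t\la P_{t-s}G(s)(x),\mathrm{d}W(s)\ra .
\]
For $\tau\leq\tau'$, the $L^1$-distance between $p_\tau(x-\cdot)$ and $p_{\tau'}(x'-\cdot)$ is $\lesssim\tau^{-1/4}\varrho((\tau,x),(\tau',x'))^{1/2}$. Hence the Burkholder--Davis--Gundy (BDG) inequality yields
\begin{equation}\label{eq:conv}
|I_{t_0}[F,G](t,x)|\preceq(t-t_0)^{1/2},\qquad|I_{t_0}[F,G](z)-I_{t_0}[F,G](z')|\preceq\varrho(z,z')^{1/2}.
\end{equation}
We always work with the continuous version.

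\begin{lemma}\label{lem:ito}
Let $w(s)=P_{s-t_0}w(t_0)+I_{t_0}[F,G](s)$, where $w(t_0)$ is an $\F_{t_0}$-measurable field with $|w(t_0,x)|\preceq1$. Let $\phi\in C^2(\R)$ be nonnegative and convex, with $\phi'$ and $\phi''$ bounded. Let $t\in(t_0,T]$, $0\leq\varphi\in C_c^\infty(\R^d)$ and $\psi(s)\coloneqq P_{t-s}\varphi$. For a stopping time $\vartheta\in[0,\infty]$, put
\[
m(s)\coloneqq\E\Big[\one_{\{s<\vartheta\}}\int\phi(w(s))\psi(s)\dd x\Big].
\]
Then for all $s_1\in[t_0,t]$,
\[
m(s_1)\leq m(t_0)+\E\int_{t_0}^{s_1}\one_{\{s<\vartheta\}}\int\big(\phi'(w)F+\tfrac12\phi''(w)\|G\|^2\big)\psi\dd x\dd s .
\]
\end{lemma}
\begin{proof}
For $\tau>0$ and each $x$, the process $w_\tau\coloneqq P_\tau w$ satisfies
$\mathrm{d}w_\tau=(\Delta w_\tau+P_\tau F)\dd s+\la P_\tau G,\mathrm{d}W\ra$.
On $\{t_0<\vartheta\}$, apply It\^o's formula to $\phi(w_\tau)\psi$ up to time $s_1\wedge\vartheta$, take expectations and integrate over $x$. We have $\phi'(w_\tau)\Delta w_\tau\leq\Delta\phi(w_\tau)$ and $\partial_s\psi=-\Delta\psi$. After integration by parts, the terms containing $\Delta w_\tau$ and $\partial_s\psi$ therefore have a nonpositive sum. Since $\phi\geq0$, this proves the claim for $(w_\tau,P_\tau F,P_\tau G)$. For each $s$, this triple converges to $(w,F,G)$ in $L^2(\P\otimes\psi(s)\mathrm{d}x)$ as $\tau\downarrow0$. Dominated convergence finishes the proof.
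\end{proof}

\section{Assumptions and solution notion}\label{sec:setting}

We study the equation
\begin{equation}\label{SPDE}
\dd u=\big(\Delta u+f(t,u)\big)\dd t+\la\sigma(t,u)e(x),\mathrm{d}W\ra\qquad\text{on }[0,T]\times\R^d .
\end{equation}
We let $\sigma$ take values in $\mathcal L(U)$, so that additive and multiplicative noise can be treated together. Equation \eqref{eq:intro} corresponds to $U=\ell^2$ and scalar $\sigma$.

\begin{assumption}\label{ass}
Let $\kappa\in(0,1)$ and $\alpha\in(\alpha_*(\kappa),\frac12)$. There are $K\geq1$ and $L\geq0$ such that:
\begin{itemize}
\item $e\colon\R^d\to U$ satisfies $\|e\|\leq K$ and $\|e(x)-e(y)\|\leq K|x-y|^\kappa$,
\item $f\colon[0,T]\times\R\to\R$ is measurable, $|f|\leq K$ and $|f(t,a)-f(t,b)|\leq L|a-b|$,
\item $\sigma\colon[0,T]\times\R\to\mathcal L(U)$ is measurable in the strong operator topology, $\|\sigma\|\leq K$ and $\|\sigma(t,a)-\sigma(t,b)\|\leq K|a-b|^\alpha$,
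\item for all $a\in\R$, $x\in\R^d$, $t\in(0,T]$ and $\tau\in(0,t\wedge1]$,
\begin{equation}\label{eq:rough}
\int_{t-\tau}^t\|\sigma(s,a)\nabla P_{t-s}e(x)\|^2\dd s\geq K^{-1}\tau^\kappa .
\end{equation}
\end{itemize}
\end{assumption}

The restriction $\alpha<\frac12$ is no loss, since a bounded H\"older function is H\"older of every smaller order. Note that $\alpha>\frac{\kappa}{1+\kappa}$ is equivalent to each of
\begin{equation}\label{eq:subcrit}
\alpha(1+\kappa)>\kappa,\qquad\frac{\alpha}{1-\alpha}>\kappa .
\end{equation}

\begin{definition}\label{def:sol}
A \emph{solution} to \eqref{SPDE} is an adapted random field $u$ with continuous paths on $[0,T]\times\R^d$, such that $u(0)$ is a.s.\ bounded and
\[
u(t)=P_tu(0)+I_0[f(\cdot,u),\sigma(\cdot,u)e](t),\qquad t\in[0,T].
\]
It is called \emph{strong} if it is adapted to the completed filtration generated by $u(0)$ and $W$.
\end{definition}

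By the stochastic Fubini theorem, the same identity holds with any later starting time in place of $0$.

By \eqref{eq:kernel}, the left-hand side of \eqref{eq:rough} is always $\lesssim\tau^\kappa$. So \eqref{eq:rough} asks that the noise be nowhere smoother than $\kappa$-H\"older. For scalar $\sigma$ with $\inf|\sigma|>0$, it follows from a property of $e$ alone.

\begin{definition}\label{def:rough}
A bounded $\kappa$-H\"older map $e\colon\R^d\to U$ is \emph{$\kappa$-rough} if for some $c>0$,
\[
\int_0^\tau\|\nabla P_se(x)\|^2\dd s\geq c\tau^\kappa,\qquad x\in\R^d,\ \tau\in(0,1].
\]
\end{definition}

\begin{example}\label{ex}
The first two statements below are proved in Appendix \ref{app}.
\begin{enumerate}[label=\alph*)]
\item Consider spatially homogeneous noise with covariance $Q$, such that $Q(0)-Q(x)$ is bounded above and below by positive multiples of $|x|^{2\kappa}$ near $0$. It is represented by $e(x)=Q(\cdot-x)$ in the reproducing kernel Hilbert space $U$ of $Q$, and $e$ is $\kappa$-rough. This includes $Q(x)=\exp(-|x|^{2\kappa})$.
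\item For $U=\R$, $c_0\in\R$ and $\epsilon\neq0$, the function $e(x)=c_0+\epsilon\sum_{n\geq0}2^{-n\kappa}\sin(2^nx_1)$ is $\kappa$-rough.
\item Let $U=U_1\oplus U_2$, $e=(e_1,e_2)$ and $\sigma=\sigma_1\oplus\mathrm{Id}$. The noise is then $\la\sigma_1(t,u)e_1,\mathrm{d}W_1\ra+\la e_2,\mathrm{d}W_2\ra$. If $e_2$ is $\kappa$-rough, then \eqref{eq:rough} holds without any lower bound on $\sigma_1$ or $e_1$.
\end{enumerate}
\end{example}

\begin{remark}\label{rem:barlow}
Condition \eqref{eq:rough} cannot be omitted from Theorem \ref{th:main} below. Take $U=\R$, $e=1$, $f=0$ and Barlow's coefficient $\sigma$ \cite{Barlow}. All other parts of Assumption \ref{ass} hold. Every solution of $\dd X=\sigma(X)\dd B$ is a spatially constant solution to \eqref{SPDE}, so pathwise uniqueness fails.
\end{remark}

\section{Pathwise uniqueness below the exponent \texorpdfstring{$1/2$}{1/2}}\label{sec:main}

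\begin{theorem}\label{th:main}
Suppose that Assumption \ref{ass} holds.
\begin{enumerate}[label=\textup{(\alph*)}]
\item\label{it:a} If $u$ and $v$ are solutions to \eqref{SPDE} on the same filtered probability space and with the same $W$, then for all $(t,x)\in[0,T]\times\R^d$,
\[
\E\big(u(t,x)-v(t,x)\big)_+\leq\exp(Lt)\,\E\big[P_t(u(0)-v(0))_+(x)\big].
\]
In particular, $u(0)\leq v(0)$ implies $u\leq v$ a.s., and pathwise uniqueness holds.
\item\label{it:b} For every $W$ and every $\F_0$-measurable initial field with bounded continuous paths, there is a strong solution $u$.
\item\label{it:c} Let $\sigma_n$ be measurable coefficients with $\sup_{t,a}\|\sigma_n(t,a)-\sigma(t,a)\|\to0$. Let $u_n$ be any solution with $\sigma_n$ in place of $\sigma$, with the same $W$ and the same initial value as $u$. Then $\E|u_n(z)-u(z)|^p\to0$ for all $z$ and all $p<\infty$.
\end{enumerate}
\end{theorem}

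On the torus $\T^d=\R^d/2\pi\mathbb Z^d$, we obtain the following additional statements.

\begin{corollary}\label{cor:torus}
Let $e$ be periodic.
\begin{enumerate}[label=\textup{(\roman*)}]
\item\label{it:local} Let $e$ be $\kappa$-rough and let $f\colon\R\to\R$ be locally Lipschitz. Let $\sigma\colon\R\to\R\setminus\{0\}$ be locally $\alpha$-H\"older with $\alpha>\alpha_*(\kappa)$. Then pathwise uniqueness holds among periodic solutions, without growth conditions on $f$ and $\sigma$.
\item\label{it:map} Let Assumption \ref{ass} hold and let $\pi_0$ be a probability measure on $C(\T^d)$. For periodic solutions with initial law $\pi_0$, the law of $(u,W)$ is unique. Moreover, there is a measurable map $\Phi_{\pi_0}$ such that every such solution equals $\Phi_{\pi_0}(u(0),W)$ a.s.
\end{enumerate}
\end{corollary}

Up to and including Lemma \ref{lem:doubling}, Assumption \ref{ass} is in force and $u$ is an arbitrary solution with $|u(0)|\leq N$ for a constant $N$. We write
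\[
F(s,y)\coloneqq f(s,u(s,y)),\qquad g(s,y)\coloneqq\sigma(s,u(s,y))e(y).
\]
Estimates are uniform on $S_{t_0}$, where $t_0\in(0,T)$ is arbitrary but fixed. Their constants depend only on $d,T,K,L,N,t_0$ and the exponents involved. In particular, they do not otherwise depend on $\sigma$ or $u$.

\subsection{The gradient near critical points}

\begin{lemma}\label{lem:basic}
For every $t\in(0,T]$ we have $u(t)\in C^1(\R^d)$ a.s., and for $t_1\in(0,t)$,
\begin{equation}\label{eq:grad}
\nabla u(t,x)=\nabla P_{t-t_1}u(t_1)(x)+\int_{t_1}^t\nabla P_{t-s}F(s)(x)\dd s+\int_{t_1}^t\la\nabla P_{t-s}g(s)(x),\mathrm{d}W(s)\ra .
\end{equation}
On $S_{t_0}$ we have $|u|+|\nabla u|\preceq1$ and $|u(z)-u(z')|\preceq\varrho(z,z')$.
\end{lemma}
\begin{proof}
By \eqref{eq:conv}, $|u|\preceq1$ and $|u(s,x)-u(s,y)|\preceq|x-y|^{1/2}$ on $S_{t_1}$. Hence, for $s\geq t_1$, the map $g(s)$ is $\gamma$-H\"older with values in $L^p(\Omega;U)$, where $\gamma\coloneqq\kappa\wedge\frac\alpha2$. By \eqref{eq:kernel} and interpolation,
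\[
\|\nabla P_\tau g(s)(x)\|\preceq\tau^{(\gamma-1)/2},\qquad
\|\nabla P_\tau g(s)(x)-\nabla P_\tau g(s)(y)\|\preceq|x-y|^{\gamma/2}\tau^{\gamma/4-1/2}.
\]
Both bounds are square integrable at $\tau=0$. The corresponding bounds for $F$ are $\tau^{-1/2}$ and $|x-y|^{\gamma/2}\tau^{-\gamma/4-1/2}$, which are integrable. By BDG, the right-hand side of \eqref{eq:grad} is therefore bounded and H\"older in $x$, with values in each $L^p(\Omega)$. So it has a version that is continuous in $x$.

By stochastic Fubini and dominated convergence, this right-hand side is the limit of $\nabla P_\tau u(t)(x)$ in $L^p(\Omega)$ as $\tau\downarrow0$, boundedly in $x$. It is thus the distributional gradient of $u(t)$, which proves that $u(t)\in C^1$ and that \eqref{eq:grad} holds.

Taking $t_1=t_0/2$ gives $|\nabla u|\preceq1$ on $S_{t_0}$, and hence the bound for spatial increments. For time increments, apply this bound and \eqref{eq:conv} to
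$u(t)-u(s)=(P_{t-s}-\mathrm{Id})u(s)+I_s[F,g](t)$.
\end{proof}

Where $\nabla u$ is small, $\sigma(\cdot,u)$ varies slowly in space, and this makes $\nabla u$ more regular there. Iterating this observation gives the next lemma.

\begin{lemma}\label{lem:gradient}
Let $\beta\in[0,\kappa)$ and $\eta>0$. For $z,z'\in S_{t_0}$,
\begin{align}
|\nabla u(z')|&\preceq|\nabla u(z)|+\varrho(z,z')^\beta,\label{eq:H}\\
|\nabla u(z')-\nabla u(z)|&\preceq r^{-\eta}\big(r^\kappa+r^\alpha|\nabla u(z)|^\alpha\big)\qquad\text{if }\varrho(z,z')\leq r\leq1.\label{eq:osc}
\end{align}
\end{lemma}
\begin{proof}
Call $\beta\in[0,\kappa)$ \emph{good} if \eqref{eq:H} holds for every $t_0>0$. By Lemma \ref{lem:basic}, $0$ is good. Let $\beta$ be good, fix $t_0$, and put $t_1\coloneqq t_0/2$.

\smallskip
\textbf{Step 1} (The integrand).
Let $z\in S_{t_0}$ and $(s,x')\in S_{t_1}$ with $\varrho(z,(s,x'))\leq R$. Integrating \eqref{eq:H} along the segment from $x'$ to $y\in\R^d$ gives
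\begin{equation}\label{eq:incr}
|u(s,y)-u(s,x')|\preceq|y-x'|\big(|\nabla u(z)|+R^\beta+|y-x'|^\beta\big).
\end{equation}
Also, $\|g(s,y)-g(s,x')\|\lesssim|y-x'|^\kappa+|u(s,y)-u(s,x')|^\alpha$. By \eqref{eq:kernel}, it follows that for $j=1,2,3$ and $0<\tau\leq R^2$,
\begin{equation}\label{eq:Pg}
\|\nabla^jP_\tau g(s)(x')\|\preceq\tau^{-j/2}\Big(\tau^{\kappa/2}+\tau^{\alpha/2}\big(|\nabla u(z)|^\alpha+R^{\alpha\beta}\big)\Big).
\end{equation}

\smallskip
\textbf{Step 2} (Increments of the gradient).
Let $z=(t,x)$ and $z'=(t',x')$ lie in $S_{t_0}$, with $\varrho(z,z')\leq r\leq1$. Put
\[
\omega(\rho)\coloneqq\rho^\kappa+\rho^{\alpha(1+\beta)}+\rho^\alpha|\nabla u(z)|^\alpha .
\]
In \eqref{eq:grad}, the stochastic part of $\nabla u(z)-\nabla u(z')$ is the terminal value of a martingale with
\[
V^2=\int_{t_1}^T\big\|\one_{\{s<t\}}\nabla P_{t-s}g(s)(x)-\one_{\{s<t'\}}\nabla P_{t'-s}g(s)(x')\big\|^2\dd s .
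\]
For $s>t-2r^2$, we estimate the two terms separately, using \eqref{eq:Pg} with $j=1$ and $R=3r$. This part of $V^2$ is $\preceq\omega(r)^2$.

For $\tau\coloneqq t-s\geq2r^2$, we differentiate along the segment from $z$ to $z'$, on which the time lag stays in $[\tau/2,3\tau/2]$. Use $\partial_\tau P_\tau=\Delta P_\tau$ and \eqref{eq:Pg} with $j=2,3$ and $R=2\sqrt\tau$. The norm in the integral is then $\preceq r\tau^{-1}\omega(\sqrt\tau)$. All three exponents of $\rho$ in $\omega$ are less than $1$, so
\[
\int_{2r^2}^\infty r^2\tau^{-2}\omega(\sqrt\tau)^2\dd\tau\lesssim\omega(r)^2 .
\]
Hence $V\preceq\omega(r)\preceq1$.

The same splitting, with $|\nabla^jP_\tau F|\lesssim\tau^{-j/2}$, bounds the increment of the drift term in \eqref{eq:grad} by a multiple of $r\log(2/r)$. The increment of the first term is $\preceq r$, since $t,t'\geq2t_1$. Lemma \ref{lem:mart} now gives, for every $\eta>0$,
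\begin{equation}\label{eq:omega}
|\nabla u(z')-\nabla u(z)|\preceq r^{-\eta}\omega(r).
\end{equation}

\smallskip
\textbf{Step 3} (Iteration).
For $\eta<\alpha$, Young's inequality gives
\[
r^{\alpha-\eta}|\nabla u(z)|^\alpha\leq|\nabla u(z)|+r^{(\alpha-\eta)/(1-\alpha)}.
\]
Use \eqref{eq:omega} and \eqref{eq:subcrit} if $\varrho(z,z')\leq1$, and $|\nabla u|\preceq1$ otherwise. We find that every nonnegative $\beta'<\min\{\kappa,\alpha(1+\beta)\}$ is good. The supremum $\beta_*$ of the good exponents therefore satisfies $\beta_*\geq\min\{\kappa,\alpha(1+\beta_*)\}$. By \eqref{eq:subcrit}, $\alpha(1+\beta)>\beta$ on $[0,\kappa]$, so $\beta_*=\kappa$. This proves \eqref{eq:H}. Finally, \eqref{eq:osc} follows from \eqref{eq:omega} by choosing $\beta<\kappa$ with $\alpha(1+\beta)\geq\kappa$.
\end{proof}

\subsection{Non-flatness of solutions}

\begin{theorem}\label{th:smallball}
For every $q\in(0,1)$, we have $\E|\nabla u(z)|^{-q}\lesssim1$ on $S_{t_0}$.
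\end{theorem}
\begin{proof}
Put $\Pi(\rho)\coloneqq\sup_{z\in S_{t_0}}\P(|\nabla u(z)|\leq\rho)$. It suffices to show that $\Pi(\rho)\lesssim\rho^q$ for every $q<1$. By \eqref{eq:subcrit}, we can fix $\beta_0\in(0,\kappa)$ and $\gamma>0$ with
\[
\alpha(1+\beta_0)=\kappa+3\gamma .
\]
Note that $\kappa+3\gamma<\min\{1,\kappa+\alpha\}$.

\smallskip
\textbf{Step 1} (Freezing the coefficient).
Let $z=(t,x)\in S_{t_0}$ and $0<r^2\leq1\wedge(t_0/2)$. Put $s_0\coloneqq t-r^2$ and $a\coloneqq u(s_0,x)$. Write $\nabla u(z)=A+\Gamma+\mathcal E$, where
\[
A\coloneqq\nabla P_{r^2}u(s_0)(x),\qquad\Gamma\coloneqq\int_{s_0}^t\la\sigma(s,a)\nabla P_{t-s}e(x),\mathrm{d}W(s)\ra .
\]
The vector $A$ is $\F_{s_0}$-measurable, and $|\Gamma|\preceq r^\kappa$. Given $\F_{s_0}$, the vector $\Gamma$ is Gaussian. By \eqref{eq:rough}, one of its coordinates has conditional variance at least $r^{2\kappa}/(dK)$. Consequently,
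\begin{equation}\label{eq:gauss}
\P\big(|A+\Gamma|\leq3r^{\kappa+\gamma}\,\big|\,\F_{s_0}\big)\lesssim r^\gamma .
\end{equation}

By \eqref{eq:grad}, the error $\mathcal E$ is the sum of a drift term of size $\lesssim r$ and a stochastic integral. The integrand of the latter is $\nabla P_{t-s}$ applied to
\[
y\mapsto\big[\sigma(s,u(s,y))-\sigma(s,u(s,x))\big]e(y)+\big[\sigma(s,u(s,x))-\sigma(s,a)\big]e(y)
\]
and evaluated at $x$. For the first summand, use \eqref{eq:incr} with $\beta=\beta_0$, $x'=x$ and $R=r$. In the second summand, the bracket does not depend on $y$, and its norm is $\preceq r^\alpha$ by Lemma \ref{lem:basic}. With $\tau=t-s$, the norm of the integrand is therefore
\[
\preceq\tau^{(\alpha-1)/2}\big(|\nabla u(z)|^\alpha+r^{\alpha\beta_0}\big)+r^\alpha\tau^{(\kappa-1)/2}.
\]
So the square root of the quadratic variation is $\preceq r^\alpha|\nabla u(z)|^\alpha+r^{\kappa+3\gamma}$. Lemma \ref{lem:mart} with $\eta=\gamma$ yields
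\begin{equation}\label{eq:err}
|\mathcal E|\preceq r^{\kappa+2\gamma}\Big(1+\big(r^{-\beta_0}|\nabla u(z)|\big)^\alpha\Big)\lesssim r^{\kappa+2\gamma}+r^{2\gamma}|\nabla u(z)| .
\end{equation}

\smallskip
\textbf{Step 2} (A recursion).
Let $\beta\in(0,\kappa)$. By \eqref{eq:err}, outside an event of probability $O(r^\infty)$ we have
\[
|\mathcal E|\leq r^{\kappa+\gamma}+\tfrac12|\nabla u(z)|\quad\text{and}\quad|\Gamma|\leq r^\beta .
\]
When these two bounds hold,
\begin{align*}
|\nabla u(z)|\leq r^{\kappa+\gamma}&\implies|A+\Gamma|\leq3r^{\kappa+\gamma}\ \text{ and }\ |A|\leq4r^\beta,\\
|A|\leq4r^\beta&\implies|\nabla u(z)|\leq12r^\beta .
\end{align*}
Use the first implication, then \eqref{eq:gauss}, and then the second implication. This gives
\[
\Pi(r^{\kappa+\gamma})\lesssim r^\gamma\,\Pi(12r^\beta)+O(r^\infty).
\]
Thus, if $\Pi(\rho)\lesssim\rho^q$, then the same holds with $q$ replaced by $(\gamma+\beta q)/(\gamma+\kappa)$. Starting from $q=0$, these exponents increase to $\gamma/(\gamma+\kappa-\beta)$. This limit tends to $1$ as $\beta\uparrow\kappa$, so any $q<1$ is exceeded in finitely many steps for a suitable $\beta$.
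\end{proof}

We deduce that small translates of $u$ are unlikely to be close to any prescribed value. It is essential that this value may depend on $u$ in an arbitrary way.

\begin{corollary}\label{cor:occ}
Let $\theta\in(0,\kappa)$ and $\eta>0$. Uniformly over $(t,x)\in S_{t_0}$, $\delta\in(0,d^{-1/2}]$ and all real random variables $Z$,
\[
\delta^{-d}\int_{[0,\delta]^d}\P\big(|u(t,x+h)-Z|\leq2\delta^{1+\theta}\big)\dd h\lesssim\delta^{\theta-\eta}.
\]
\end{corollary}
\begin{proof}
Let $\chi(h)$ be the indicator of the event in the integral, and let $\bar\chi$ be its average over $[0,\delta]^d$. Put $D\coloneqq\nabla u(t,x)$ and
\[
\zeta(h)\coloneqq\one_{\{|D|\geq\delta^\theta\}}\sqrt d\,\frac{|\nabla u(t,x+h)-D|}{|D|}.
\]
By \eqref{eq:osc}, $\zeta(h)\preceq\delta^{-\eta'}(\delta^{\kappa-\theta}+\delta^{\alpha-\theta(1-\alpha)})$ for every $\eta'>0$. Both exponents in the bracket are positive, by \eqref{eq:subcrit}. Hence $\E(\zeta(h)-\frac12)_+=O(\delta^\infty)$.

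On $\{|D|\geq\delta^\theta\}$, choose a coordinate $i$ with $|D_i|\geq|D|/\sqrt d$. Then
\[
\chi(h)\leq\chi(h)\frac{\partial_iu(t,x+h)}{D_i}+\tfrac12\chi(h)+\big(\zeta(h)-\tfrac12\big)_+ .
\]
By the substitution rule, $\int_0^\delta\chi(h)\,\partial_iu(t,x+h)\dd h_i$ is an oriented integral of the indicator of an interval of length $4\delta^{1+\theta}$. Its modulus is therefore at most $4\delta^{1+\theta}$. Averaging over $h$ gives
\[
\bar\chi\leq\frac{8\sqrt d\,\delta^\theta}{|D|}+2\delta^{-d}\int_{[0,\delta]^d}\big(\zeta(h)-\tfrac12\big)_+\dd h .
\]
Since $\bar\chi\leq1$, this also holds on $\{|D|<\delta^\theta\}$. For any $q\in(0,1)$ we obtain
\[
\E\bar\chi\lesssim\E\min\{1,\delta^\theta/|D|\}+O(\delta^\infty)\leq\delta^{q\theta}\,\E|D|^{-q}+O(\delta^\infty).
\]
Now apply Theorem \ref{th:smallball} with $q$ close to $1$.
\end{proof}

\subsection{A corrector for the shifted noise}

For $h\in[0,\delta]^d$, the translate $u^h(t,x)\coloneqq u(t,x+h)$ solves \eqref{SPDE} with the additional noise term $\la\RR^h,\mathrm{d}W\ra$, where
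\[
\RR^h(s,x)\coloneqq\sigma(s,u^h(s,x))\big(e(x+h)-e(x)\big).
\]
We can afford such a term if it is smaller than $\delta^{1/2}$ by a power of $\delta$. For $\kappa\leq\frac12$, we first have to remove its high frequencies.

\begin{lemma}\label{lem:corrector}
There exist $\theta\in(0,\kappa)$ with $2\alpha(1+\theta)>1$, and $\mu>\frac12$, such that the following holds. For $\delta\in(0,1]$ and $h\in[0,\delta]^d$, we can write $\RR^h=\RR_0^h+\RR_1^h$ with uniformly bounded, progressively measurable fields. On $S_{t_0}$, the field $Y^h\coloneqq I_{t_0}[0,\RR_1^h]$ satisfies
\begin{equation}\label{eq:corrector}
\E|Y^h(z)|\lesssim\delta,\qquad\P\big(|Y^h(z)|>\delta^{1+\theta}\ \text{ or }\ \|\RR_0^h(z)\|>\delta^\mu\big)=O(\delta^\infty).
\end{equation}
\end{lemma}
\begin{proof}
If $\kappa>\frac12$, take $\RR_1^h=0$ and $\mu\in(\frac12,\kappa)$, and note that $\|\RR^h\|\lesssim\delta^\kappa$. Since $2\alpha(1+\kappa)>2\kappa>1$, any $\theta<\kappa$ close to $\kappa$ will do.

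Let $\kappa\leq\frac12$. Since $\frac12>\alpha>\frac{1-\kappa}{2-\kappa}>\frac12-\kappa$, we have $\frac12<\alpha+\kappa<1$. We claim that for $s\in[t_0,T]$ and $\tau>0$,
\begin{equation}\label{eq:young}
\|P_\tau\RR^h(s)(x)\|\preceq\delta\tau^{(\kappa-1)/2}+\delta^{\alpha+\kappa}.
\end{equation}
Write $\RR^h(s)=b\,e_h$ with $b\coloneqq\sigma(s,u^h(s))$ and $e_h\coloneqq e(\cdot+h)-e$. By Lemma \ref{lem:basic} and \eqref{eq:kernel},
\[
\|b(y)-b(y')\|\preceq|y-y'|^\alpha,\qquad\|P_\tau e_h(y)\|\lesssim\min\{\delta^\kappa,\delta\tau^{(\kappa-1)/2}\}.
\]
Put $\tau_n\coloneqq2^{-n}\tau$ and $J_n\coloneqq P_{\tau-\tau_n}(bP_{\tau_n}e_h)$. Then $\|J_0\|\lesssim\delta\tau^{(\kappa-1)/2}$ and $J_n\to P_\tau\RR^h(s)$. For $n\geq1$,
\[
J_n-J_{n-1}=P_{\tau-2\tau_n}\Big[y\mapsto\int p_{\tau_n}(y-y')\big(b(y')-b(y)\big)P_{\tau_n}e_h(y')\dd y'\Big].
\]
Hence $\|J_n-J_{n-1}\|\preceq\tau_n^{\alpha/2}\min\{\delta^\kappa,\delta\tau_n^{(\kappa-1)/2}\}$. As $\alpha>0$ and $\alpha+\kappa<1$, these bounds sum to $\lesssim\delta^{\alpha+\kappa}$. This proves \eqref{eq:young}.

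As $\nu\uparrow\frac1{2(1-\kappa)}$, we have $1-\nu(1-\kappa)\downarrow\frac12$ and $1+\nu\kappa\uparrow\frac{2-\kappa}{2(1-\kappa)}$. We can therefore choose $\nu\in(0,1)$ with
\[
\mu_0\coloneqq1-\nu(1-\kappa)\in(\tfrac12,\alpha+\kappa),\qquad2\alpha(1+\nu\kappa)>1 .
\]
Put $\lambda\coloneqq\delta^\nu$, so that $\delta\lambda^{\kappa-1}=\delta^{\mu_0}$. Define $\RR_0^h\coloneqq P_{\lambda^2}\RR^h$ and $\RR_1^h\coloneqq\RR^h-\RR_0^h$.

For $\tau\leq3\lambda^2$, the first term in \eqref{eq:young} dominates the second up to a constant. Thus $\|\RR_0^h\|\preceq\delta^{\mu_0}$, and $\|P_\tau\RR_1^h\|\preceq\delta\tau^{(\kappa-1)/2}$ for $\tau\leq2\lambda^2$. For $\tau>2\lambda^2$, the bound $\|p_{\tau-\lambda^2}-p_\tau\|_{L^1}\lesssim\lambda^2/\tau$ gives
\[
\|P_\tau\RR_1^h\|=\|(P_{\tau-\lambda^2}-P_\tau)\RR_0^h\|\preceq\lambda^2\tau^{-1}\delta^{\mu_0}.
\]
By BDG, $|Y^h|\preceq\delta\lambda^\kappa+\lambda\delta^{\mu_0}=2\delta^{1+\nu\kappa}$. It remains to take $\mu\in(\frac12,\mu_0)$ and $\theta<\nu\kappa$ close to $\nu\kappa$.
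\end{proof}

\subsection{Proof of the main results}

All parts of Theorem \ref{th:main} follow from one estimate. Only $u$ needs to be non-flat in it. The second field may therefore have a different coefficient, and its coefficients may be switched off at a stopping time.

\begin{lemma}\label{lem:doubling}
Let $\tilde\sigma$ be a measurable coefficient with $\Theta\coloneqq\sup_{s,a}\|\tilde\sigma(s,a)-\sigma(s,a)\|\leq1$, and let $\vartheta\in[0,\infty]$ be a stopping time. Let $v$ be a continuous adapted field with $|v(0)|\leq N$ and
\begin{equation}\label{eq:stopped}
v(t)=P_tv(0)+I_0\big[\one_{[0,\vartheta)}f(\cdot,v),\one_{[0,\vartheta)}\tilde\sigma(\cdot,v)e\big](t).
\end{equation}
There is $c=c(\alpha,\kappa)>0$ such that for all $t\in(t_0,T]$, $\delta\in(0,d^{-1/2}]$ and probability densities $\varphi\in C_c^\infty(\R^d)$,
\[
\E\Big[\one_{\{t<\vartheta\}}\int(u-v)_+(t)\,\varphi\dd x\Big]\leq\exp(Lt)\,\E\int(u-v)_+(t_0)\,P_{t-t_0}\varphi\dd x+C\big(\delta^c+\Theta^2\delta^{-2}\big).
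\]
\end{lemma}
\begin{proof}
Take $\theta$ and $\mu$ from Lemma \ref{lem:corrector} and put $\eps\coloneqq\delta^{1+\theta}$. Choose a convex $\phi\in C^2(\R)$ that vanishes on $(-\infty,0]$ and satisfies $\phi'=1$ on $[\eps,\infty)$ and $\phi''\leq2/\eps$. Then $a_+-\eps\leq\phi(a)\leq a_+$.

Fix $h\in[0,\delta]^d$. We apply Lemma \ref{lem:ito}, with $m$ and $\psi$ as defined there, to
\[
w\coloneqq u^h-Y^h-v .
\]
For $s<\vartheta$, its drift and diffusion coefficients are
\[
F^h=f(s,u^h)-f(s,v),\qquad G^h=\big(\sigma(s,u^h)-\tilde\sigma(s,v)\big)e+\RR_0^h .
\]
Since $0\leq\phi'\leq\one_{(0,\infty)}$, we have $\phi'(w)F^h\leq L(\phi(w)+\eps+|Y^h|)$.

For the second order term, suppose first that $|Y^h|\leq\eps$ and $\|\RR_0^h\|\leq\delta^\mu$. Then $\phi''(w)\neq0$ implies $|u^h-v|\leq2\eps$, so
\[
\phi''(w)\|G^h\|^2\lesssim\eps^{-1}\big(\eps^{2\alpha}+\delta^{2\mu}+\Theta^2\big)\one_{\{|u^h-v|\leq2\eps\}} .
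\]
By \eqref{eq:corrector}, the remaining event has probability $O(\delta^\infty)$, and on it $\phi''(w)\|G^h\|^2\lesssim\eps^{-1}$. Note that $\int\psi(s)\dd x=1$. Lemma \ref{lem:ito} and Gronwall's inequality now give
\begin{equation}\label{eq:gronwall}
m(t)\leq\exp(Lt)\,m(t_0)+C\delta+C\eps^{-1}\big(\eps^{2\alpha}+\delta^{2\mu}+\Theta^2\big)\Lambda(h),
\end{equation}
where
\[
\Lambda(h)\coloneqq\int_{t_0}^t\int\P\big(|u(s,x+h)-v(s,x)|\leq2\eps\big)\psi(s,x)\dd x\dd s .
\]

On $S_{t_0}$, Lemma \ref{lem:basic} and \eqref{eq:corrector} yield
\[
\E|\phi(w)-(u-v)_+|\leq\eps+\E|u^h-u|+\E|Y^h|\lesssim\delta .
\]
We may thus replace $\phi(w)$ by $(u-v)_+$ in $m(t)$ and $m(t_0)$. After this replacement, only $\Lambda(h)$ depends on $h$ in \eqref{eq:gronwall}. By Corollary \ref{cor:occ} with $Z=v(s,x)$, the average of $\Lambda$ over $[0,\delta]^d$ is $\lesssim\delta^{\theta-\eta}$. The average of the last term in \eqref{eq:gronwall} is therefore
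\[
\lesssim\delta^{-1-\eta}\big(\delta^{2\alpha(1+\theta)}+\delta^{2\mu}+\Theta^2\big).
\]
Since $2\alpha(1+\theta)>1$ and $2\mu>1$, the claim follows by taking $\eta$ small.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{th:main}}]
Conditioning on an event in $\F_0$ preserves the Brownian motion and the equation. We may therefore partition $\Omega$ according to the supremum norms of the initial values, and assume that these norms are bounded by a constant $N$. For \ref{it:c}, this reduction also uses that $|u_n-u|\preceq1$ by \eqref{eq:conv}, whatever the initial value.

\smallskip
\textbf{Step 1} (Proof of \ref{it:a}).
Apply Lemma \ref{lem:doubling} with $\tilde\sigma=\sigma$ and $\vartheta=\infty$. First let $\delta\downarrow0$, and then let $t_0\downarrow0$, using continuity and $|u|+|v|\preceq1$. We obtain
\[
\E\int(u-v)_+(t)\,\varphi\dd x\leq\exp(Lt)\,\E\int(u(0)-v(0))_+\,P_t\varphi\dd x .
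\]
Letting $\varphi$ concentrate at $x$ gives \ref{it:a}.

\smallskip
\textbf{Step 2} (Proof of \ref{it:b}).
Let $\sigma_n$ be the mollification of $\sigma$ in its second variable at scale $1/n$. It is Lipschitz in that variable, has the same supremum and H\"older bounds as $\sigma$, and satisfies $\|\sigma_n-\sigma\|\leq Kn^{-\alpha}$. Since $\int_0^\tau\|\nabla P_se\|^2\dd s\lesssim\tau^\kappa$, the triangle inequality shows that for large $n$, the coefficient $\sigma_n$ satisfies Assumption \ref{ass} with $4K$ in place of $K$.

Picard iteration gives a strong solution $u_n$ with coefficient $\sigma_n$. By \eqref{eq:conv}, $\E|u_n-u_k|(t_0,x)\leq C_0t_0^{1/2}$, where $C_0$ does not depend on $t_0$. Apply Lemma \ref{lem:doubling} to $(u_n,u_k)$ and to $(u_k,u_n)$. Its constants do not depend on $n$ or $k$, so
\[
\limsup_{n,k\to\infty}\E\int|u_n-u_k|(t)\,\varphi\dd x\leq\exp(LT)\,C_0t_0^{1/2}+2C\delta^c .
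\]
Letting $\delta\downarrow0$ and then $t_0\downarrow0$ shows that the left-hand side vanishes.

By \eqref{eq:conv}, the fields $u_n(t)-P_tu(0)$ are bounded and H\"older continuous in $(t,x)$ with values in each $L^p(\Omega)$, uniformly in $n$. It follows that $u_n(z)$ converges in $L^p(\Omega)$ for every $z$, and that the limit has a continuous version $u$. Since $\sigma_n\to\sigma$ uniformly and the coefficients are bounded and continuous in $a$, we can pass to the limit in the equation. Thus $u$ is a solution. It is strong because each $u_n$ is.

\smallskip
\textbf{Step 3} (Proof of \ref{it:c}).
The field $-u$ solves \eqref{SPDE} with coefficients $-f(t,-a)$ and $-\sigma(t,-a)$, which again satisfy Assumption \ref{ass}. Applying Lemma \ref{lem:doubling} to $(-u,-v)$, we see that it also holds with $(v-u)_+$ in place of $(u-v)_+$. Now use both versions with $v=u_n$, and argue as in Step 2.
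\end{proof}

\begin{proof}[\textbf{Proof of Corollary \ref{cor:torus}}]
\ref{it:local}: We may assume that $\alpha<\frac12$. Compose $f$ and $\sigma$ with the projection onto $[-n,n]$. The resulting coefficients satisfy Assumption \ref{ass}. Let $v$ be a periodic solution to the original equation, and let $u_n$ be the solution to the truncated equation with initial value $v(0)$.

Put $\vartheta_n\coloneqq\inf\{t\leq T:\sup_x|v(t,x)|\geq n\}$, with $\inf\varnothing=\infty$. Before $\vartheta_n$, the field $v$ coincides with a field satisfying \eqref{eq:stopped} for the truncated coefficients and $\vartheta=\vartheta_n$. Apply Lemma \ref{lem:doubling} with both signs and $\Theta=0$, and let $\delta\downarrow0$ and then $t_0\downarrow0$. This gives $v=u_n$ on $[0,\vartheta_n)$. By periodicity and continuity, a.s.\ $\vartheta_n=\infty$ for large $n$. Since $u_n$ depends only on $v(0)$ and $W$, pathwise uniqueness follows.

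\ref{it:map}: We use \cite[Th.\ 3.1]{Theewis}. For a fixed initial law, it states that weak existence and pathwise uniqueness imply joint weak uniqueness and the existence of a measurable map producing a solution from any initial value with that law and any $W$. We apply it with path space $C([0,T];C(\T^d))$, with the drift $\Delta u+f(t,u)$ valued in $H^{-2}(\T^d)$, and with the diffusion coefficient $k\mapsto\la\sigma(t,u)e,k\ra$, which is Hilbert--Schmidt from $U$ to $L^2(\T^d)$. Testing against Fourier modes shows that its analytically strong solutions are exactly the periodic solutions of Definition \ref{def:sol}.

Theorem \ref{th:main} provides pathwise uniqueness and existence. The solution with periodic initial value is periodic, by uniqueness. Hence the cited theorem applies, and pathwise uniqueness shows that every solution is given by the resulting map.
\end{proof}

\appendix
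\section{Rough noise profiles}\label{app}

\begin{proof}[Proof of Example \ref{ex}a)]
We have $\la e(x),e(y)\ra=Q(x-y)$, so $e$ is bounded and $\|e(x)-e(y)\|^2=2(Q(0)-Q(x-y))$. Thus $e$ is $\kappa$-H\"older. Moreover, $\|\nabla P_se(x)\|^2=-\Delta P_{2s}Q(0)$, and therefore
\[
\int_0^\tau\|\nabla P_se(x)\|^2\dd s=\frac12\int p_{2\tau}(y)\big(Q(0)-Q(y)\big)\dd y .
\]
The integrand on the right is nonnegative. Restricting to $|y|\leq c'\sqrt\tau$, for a small $c'>0$, gives the lower bound $c\tau^\kappa$.
\end{proof}

\begin{proof}[Proof of Example \ref{ex}b)]
We may take $c_0=0$ and $\epsilon=1$. H\"older continuity follows from $\sum_n2^{-n\kappa}\min\{2,2^n|x-y|\}\lesssim|x-y|^\kappa$. For the lower bound, it suffices to consider $\tau=4^{-n}$ with $n\geq0$. Put $b_j\coloneqq\cos(2^{n+j}x_1)$ for $j\geq-n$, and $b_j\coloneqq0$ otherwise. By scaling,
\[
\int_0^{\tau}|\nabla P_se(x)|^2\dd s=\tau^\kappa\Psi(b),\qquad\Psi(b)\coloneqq\int_0^1\Big|\sum_{j\in\mathbb Z}b_j2^{j(1-\kappa)}\exp(-4^js)\Big|^2\dd s .
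\]
The sequence $b$ belongs to the set $\mathcal K\coloneqq\{b\in[-1,1]^{\mathbb Z}:b_1=2b_0^2-1\}$, which is compact in the product topology and does not contain $0$. The series is dominated by a multiple of $s^{(\kappa-1)/2}$, so $\Psi$ is continuous on $\mathcal K$.

If $\Psi(b)=0$, then the series vanishes for all $s>0$ by analyticity, and $b=0$ by uniqueness of Laplace transforms. Hence $\min_{\mathcal K}\Psi>0$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Barlow} M.\,T. Barlow. One dimensional stochastic differential equations with no strong solution. \emph{J. London Math. Soc. (2)} 26 (1982), 335--347.

\bibitem{DGG} K. Dareiotis, M. Gerencs\'er and B. Gess. Entropy solutions for stochastic porous media equations. \emph{J. Differential Equations} 266 (2019), 3732--3763.

\bibitem{DR} A. Debussche and M. Romito. Existence of densities for the 3D Navier--Stokes equations driven by Gaussian noise. \emph{Probab. Theory Related Fields} 158 (2014), 575--596.

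\bibitem{DV} A. Debussche and J. Vovelle. Scalar conservation laws with stochastic forcing. \emph{J. Funct. Anal.} 259 (2010), 1014--1042.

\bibitem{FP} N. Fournier and J. Printems. Absolute continuity for some one-dimensional processes. \emph{Bernoulli} 16 (2010), 343--360.

\bibitem{Han} Y. Han. Weak uniqueness for the stochastic heat equation with nondegenerate diffusion: the full H\"older regime. arXiv:2611.07310.

\bibitem{Kruzkov} S.\,N. Kru\v{z}kov. First order quasilinear equations in several independent variables. \emph{Math. USSR-Sb.} 10 (1970), 217--243.

\bibitem{Kurtz} T.\,G. Kurtz. Weak and strong solutions of general stochastic models. \emph{Electron. Commun. Probab.} 19 (2014), no.\ 58.

\bibitem{LeGall} J.-F. Le Gall. Applications du temps local aux \'equations diff\'erentielles stochastiques unidimensionnelles. \emph{S\'eminaire de Probabilit\'es XVII}, Lecture Notes in Math.\ 986, Springer, 1983, 15--31.

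\bibitem{LXY} P.-S. Li, J. Xiong and X. Yang. Pathwise uniqueness for the stochastic heat equation with a $3/4$-H\"older diffusion coefficient. arXiv:2611.26544.

\bibitem{MP} L. Mytnik and E. Perkins. Pathwise uniqueness for stochastic heat equations with H\"older continuous coefficients: the white noise case. \emph{Probab. Theory Related Fields} 149 (2011), 1--96.

\bibitem{MPS} L. Mytnik, E. Perkins and A. Sturm. On pathwise uniqueness for stochastic heat equations with non-Lipschitz coefficients. \emph{Ann. Probab.} 34 (2006), 1910--1959.

\bibitem{Nakao} S. Nakao. On the pathwise uniqueness of solutions of one-dimensional stochastic differential equations. \emph{Osaka J. Math.} 9 (1972), 513--518.

\bibitem{Ond} M. Ondrej\'at. Uniqueness for stochastic evolution equations in Banach spaces. \emph{Dissertationes Math.} 426 (2004).

\bibitem{OW} F. Otto and H. Weber. Quasilinear SPDEs via rough paths. \emph{Arch. Ration. Mech. Anal.} 232 (2019), 873--950.

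\bibitem{RS} T. Rippl and A. Sturm. New results on pathwise uniqueness for the heat equation with colored noise. \emph{Electron. J. Probab.} 18 (2013), no.\ 77.

\bibitem{SZ} K. Schmitz and A. Zimmermann. Well-posedness of stochastic evolution equations with H\"older continuous noise. arXiv:2403.11917.

\bibitem{Theewis} E.\,S. Theewis. The Yamada--Watanabe--Engelbert theorem for SPDEs in Banach spaces. arXiv:2502.00189.

\bibitem{Viot} M. Viot. \emph{Solutions faibles d'\'equations aux d\'eriv\'ees partielles stochastiques non lin\'eaires}. Th\`ese, Universit\'e Paris VI, 1976.

\bibitem{YW} T. Yamada and S. Watanabe. On the uniqueness of solutions of stochastic differential equations. \emph{J. Math. Kyoto Univ.} 11 (1971), 155--167.

\end{thebibliography}

\end{document}
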